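\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{conj}{ACC conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cont}{Cont}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cY}{\mathcal Y}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}

\begin{document}

\title[ACC for minimal log discrepancies]{The ascending chain condition for minimal log discrepancies of threefolds and of smooth varieties}
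\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's ACC conjecture for minimal log discrepancies for all threefold pairs. In every dimension we prove it on smooth varieties, on quotient singularities, and for finite quotients of klt local complete intersections. We also prove the boundedness conjecture of Musta\c{t}\u{a} and Nakamura, and uniform ideal-adic semicontinuity, on smooth varieties of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. For a log canonical (lc) pair $(X,B)$ and a point $x\in X$ of positive codimension, $\mld_x(X,B)$ is the least log discrepancy $a_E(X,B)$ of a prime divisor $E$ over $X$ with centre $\overline{\{x\}}$.

Moraga \cite{Mor} proved termination of pseudo-effective fourfold flips by attaching to a sequence of flips a non-decreasing sequence of log canonical thresholds. The construction of these thresholds needs pseudo-effectivity. Log discrepancies improve under every flip, and Shokurov \cite{Sh2} showed that termination in all dimensions follows from two conjectures about them. One is Ambro's lower semicontinuity conjecture. The other dates from 1988 \cite{Sh1}.

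\begin{conj}
Fix $n$ and a set $I\subset[0,1]$ satisfying the descending chain condition (DCC). The numbers $\mld_x(X,B)$, where $(X,B)$ is an lc pair of dimension $n$ with coefficients in $I$, satisfy the ascending chain condition (ACC).
\end{conj}

Recent preprints prove termination for lc fourfolds with rational boundary \cite{OAI}, and for klt pairs with $B$ or $K_X+B$ big \cite{Has}. Landi \cite{Lan} has announced a proof of lower semicontinuity. This leaves the ACC conjecture as the missing part of Shokurov's programme.

\subsection*{What was known}
The conjecture holds for surfaces (Alexeev \cite{Ale}, Shokurov), for toric pairs \cite{Bor,Am2}, and for exceptional singularities \cite{HLS}. In dimension three it was known
\begin{itemize}
\item for values in $[1-\delta,\infty)$, where $\delta=\delta(I)>0$ \cite{HLL};
\item for $B=0$ and values in $[5/6,\infty)$ \cite{Jia,LL};
\item for smooth $X$ \cite{Ka2}, and for $X$ in a bounded family \cite{CL}.
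\end{itemize}
On smooth varieties of dimension at least four it was known for finite $I$ \cite{Ka1}, but not for general $I$. Musta\c{t}\u{a} and Nakamura \cite{MN} conjectured that on a fixed klt germ the minimal log discrepancy is computed by a divisor of bounded discrepancy. On smooth varieties this was known for surfaces and for monomial ideals \cite{MN}, and in dimension three \cite{Ka2}.

\subsection*{Results}

\begin{introthm}\label{A}
The ACC conjecture holds in dimension three.
\end{introthm}

In the next theorem we put $\mld_x(X,\fa)=-\infty$ if some divisor with centre $x$ has negative log discrepancy, and we say that any such divisor computes it.

\begin{introthm}\label{B}
Fix $n$ and a DCC set $I\subset\R_{>0}$. There is an integer $N$ with the following property. Let $x$ be a closed point of a smooth variety $X$ of dimension $n$, and let $\fa=\prod\fa_j^{e_j}$ be a formal product of nonzero ideals with $e_j\in I$. Then:
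\begin{enumerate}
\item $\mld_x(X,\fa)$ is computed by a divisor $E$ with $a_E(X)\le N$;
\item $\mld_x(X,\fa)$ depends only on the exponents $e_j$ and the ideals $\fa_j+\fm_x^N$.
\end{enumerate}
Moreover, these minimal log discrepancies satisfy the ACC.
\end{introthm}

We call $(X,B)$ an \emph{lci quotient with coefficients in $I$} at a closed point $x$ if the following holds \'etale locally at $x$. First, $X=V/G$, where $G$ is a finite group acting faithfully on a klt local complete intersection $V$. Second, the pull-back of $K_X+B$ is $K_V+\sum e_jD_j$, where $e_j\in I$ and the $D_j$ are $G$-invariant effective Cartier divisors. The order of $G$ is not bounded, and $G$ need not act freely in codimension one. Every pair with coefficients in $I$ on a variety with quotient singularities is of this form.

\begin{introthm}\label{C}
Fix $n$ and a DCC set $I\subset\R_{>0}$. The numbers $\mld_x(X,B)$, where $(X,B)$ is an lc pair of dimension $n$ which is an lci quotient with coefficients in $I$ at $x$, satisfy the ACC.
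\end{introthm}

\begin{introcor}\label{D}
In any dimension, a sequence of flips of projective klt pairs $(X_i,B_i)$ is finite if every $X_i$ has quotient singularities.
\end{introcor}

We do not prove the ACC conjecture for arbitrary singularities in dimension at least four, so we do not obtain termination in general. None of the 2026 preprints cited above is used in the proofs.

\subsection*{Method}
Minimal log discrepancies on smooth varieties are computed by codimensions of contact loci of arcs \cite{EMY,ELM}. We allow the ideals to depend on the arc parameter $t$, and prove in that setting that bounded contact orders suffice (Theorem~\ref{core}). There are two steps.

For ideals in a finite-dimensional family we toroidalize the family. Large contact order with a vertical divisor allows a degeneration to a smaller family. Large contact order with a horizontal divisor can be reduced directly.

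For arbitrary ideals we fix the coordinates in which a contact locus is comparatively large. The resulting slices lie in such small $t$-adic balls that the ideals can be truncated in bounded degree, and the first step applies.

Our use of toroidalization to lift arcs is in the spirit of Denef \cite{Den}. Section~\ref{sec:twisted} follows Ein--Musta\c{t}\u{a}--Yasuda \cite{EMY} and Nakamura--Shibata \cite{NS}. Replacing a group element by a power, as in Section~\ref{sec:acc}, is the idea behind the toric case \cite{Bor,Am2}. Passing from threefolds to quotients of cDV points goes back to Reid, and was used for minimal log discrepancies by Jiang \cite{Jia}.

We write $\N=\{0,1,2,\dots\}$, and $|m|$ for the sum of the entries of a vector $m$.

\section{Contact loci over $k[[t]]$}

Put $R=k[[t]]$ and $R_l=R/t^l$. A \emph{cylinder} in $R^n$ is the inverse image of a constructible subset of $R_l^n=k^{nl}$ for some $l$. Codimension, irreducible components and open subsets of cylinders are defined at any sufficiently high level $l$. The empty set has codimension $\infty$. We use two elementary facts about an irreducible cylinder $Z$.

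\begin{enumerate}
\item[(C1)] A nonzero $P\in k[y_1,\dots,y_n][[t]]$ does not vanish identically on $Z$, because $Z$ contains a ball. Hence $\ord_tP$ is bounded on a nonempty open subset of $Z$.
\item[(C2)] If finitely many cylinders cover a nonempty open subset $Z^\circ\subset Z$, then one of them meets $Z^\circ$ and has codimension at most $\codim Z$.
\end{enumerate}

Let $\fa=(\fa_1,\dots,\fa_s)$ be a tuple of ideals of $k[y_1,\dots,y_n][[t]]$. For $m\in\N^s$ put
\[
\Cont_\fa(m)=\{y\in R^n:\ \ord_t\fa_j(y)\ge m_j\text{ for all }j\},
\qquad c_\fa(m)=\codim\Cont_\fa(m).
\]
These depend only on the ideals $\fa_j$ modulo $t^{m_j}$. Given $e\in\R_{>0}^s$ and $a\in\R$, we call $m$ a \emph{witness} for $(\fa,e,a)$ if
\[
c_\fa(m)-e\cdot m\le a .
\]

\begin{theorem}\label{core}
Fix $n$, $s$, a number $a_0>0$, and a bounded DCC set $I\subset\R_{>0}$. There is an integer $N$ such that, for every $\fa$, every $e\in I^s$ and every $a\in[-a_0,a_0]$, if $(\fa,e,a)$ has a witness, then it has a witness $m$ with $|m|\le N$.
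\end{theorem}

We first record two standard tools. A \emph{chart of order $\kappa$} is a smooth affine formal $R$-scheme $\cY$ of relative dimension $n$ with irreducible special fibre, together with functions $h=(h_1,\dots,h_n)$ on $\cY$, such that
\begin{itemize}
\item $h\colon\cY(R)\to R^n$ is injective, and
\item $dh_1\wedge\dots\wedge dh_n$ is $t^\kappa$ times a generator of $\Omega^n_{\cY/R}$.
\end{itemize}
The set $\cY(R_l)$ is a smooth irreducible variety of dimension $nl$. The next lemma is the smooth case of the change of variables lemma of \cite{DL}.

\begin{lemma}\label{chart}
The image of a chart of order $\kappa$ is an irreducible cylinder of codimension $\kappa$. For $l>2\kappa$, the nonempty fibres of $\cY(R_l)\to R_l^n$ have dimension $\kappa$.
\end{lemma}

\begin{proof}
Put $q=l-\kappa>\kappa$. Let $\xi\in\cY(R)$, and let $J$ be the Jacobian matrix of $h$ at $\xi$ in local coordinates. Then $h(\xi+t^qv)\equiv h(\xi)+t^qJv$ modulo $t^{2q}$, and $t^qJ^{-1}$ has entries in $tR$. By Newton's method, $h$ maps $\xi+t^qR^n$ onto $h(\xi)+t^qJR^n$, which contains $h(\xi)+t^lR^n$. So the image is a cylinder of level $l$. By injectivity, the fibre through $\xi$ at level $l$ consists of the points $\xi+t^qv$ with $v\in\ker(J\colon R_\kappa^n\to R_\kappa^n)$. This kernel has dimension $\kappa$.
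\end{proof}

\begin{lemma}\label{semi}
Let the ideals of $\fa_\lambda$ be generated by elements of $k[\lambda,y][[t]]$, and let $y_\lambda\in k[\lambda][[t]]^n$. Suppose that, for every $\lambda\in k^*$, the point $y_\lambda$ lies on a component of $\Cont_{\fa_\lambda}(m)$ of codimension at most $c$. Then $c_{\fa_0}(m)\le c$.
\end{lemma}

\begin{proof}
For $l\ge|m|$, the contact loci are the fibres of a closed subscheme of $\A^1\times R_l^n$ over $\A^1$. The section $y_\lambda$ lies in this subscheme. Apply upper semicontinuity of the local fibre dimension along the section.
\end{proof}

\section{Ideals in a finite-dimensional family}

Let $S$ be an irreducible affine variety, and let $\fA_1,\dots,\fA_s\subset k[S][y_1,\dots,y_n]$ be ideals. Each $b\in S(R)$ gives a tuple $\fA(b)$ of ideals of $R[y]$. We write $c_b$ for $c_{\fA(b)}$.

\begin{proposition}\label{family}
Let $I\subset\R_{>0}$ be a bounded DCC set. There is a constant $C$ such that, for all $b\in S(R)$, $e\in I^s$ and $a\in\R$, if $(\fA(b),e,a)$ has a witness, then it has a witness $m$ with $|m|\le C(1+|a|)$.
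\end{proposition}

The linear dependence on $|a|$ is needed in Section~\ref{sec:slice}.

Assume for now that all $\fA_j$ are nonzero. Blow them up and apply the weak toroidalization theorem of Abramovich, Denef and Karu \cite[Theorem 1.1]{ADK}. We obtain proper birational morphisms $\sigma\colon W\to S\times\A^n$ and $\tau\colon S'\to S$ from smooth varieties, a morphism $\pi\colon W\to S'$ over $S$, and simple normal crossing divisors $E=\sum E_i$ on $W$ and $F$ on $S'$, such that:
\begin{itemize}
\item $\sigma$ is an open immersion on $W\setminus E$, and $\fA_j\mathcal O_W=\mathcal O_W(-\sum_i\mu_{ji}E_i)$;
\item $\pi$ is toroidal, hence log smooth. Thus $\pi^{-1}(F)\subset E$, and $\pi^*\Omega_{S'}(\log F)$ is a subbundle of $\Omega_W(\log E)$.
\end{itemize}
The quotient bundle has rank $n$ and is generated by $dy_1,\dots,dy_n$ on $W\setminus E$. So the section $dy_1\wedge\dots\wedge dy_n$ of its determinant has a divisor of the form $\sum\kappa_iE_i$.

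Call $E_i$ \emph{vertical} if $\pi(E_i)\subset F$, and \emph{horizontal} otherwise. Call an arc $\gamma\in W(R)$ \emph{good} if it is not contained in $E$. Its \emph{contact vector} $u$ has entries $u_i=\ord_\gamma E_i$. We write $\mu u\in\N^s$ for the vector with entries $\sum_i\mu_{ji}u_i$.

\begin{lemma}\label{tor}
There is a proper closed subset $S_1\subset S$ containing $\tau(F)$ such that the following hold.
\begin{enumerate}
\item Let $\gamma$ be a good arc with contact vector $u$, and let $\sigma(\gamma)=(b,y)$. Then $y$ lies in the image of a chart of order $\kappa\cdot u$, and this image is contained in $\Cont_{\fA(b)}(\mu u)$.
\item If $b\notin S_1(R)$ and $c_b(m)<\infty$, then there is a good arc over $b$ whose contact vector satisfies $\mu u\ge m$ and $\kappa\cdot u\le c_b(m)$.
\item Let $u$ be the contact vector of a good arc over $b$. Let $u'$ be obtained by replacing its positive horizontal entries by arbitrary positive integers. Then $u'$ is also the contact vector of a good arc over $b$.
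\end{enumerate}
\end{lemma}

\begin{proof}
Cover $W$ by finitely many affine open sets $U$, each mapping into an affine open set $U'\subset S'$. We choose them with \'etale coordinates $z_i$ on $U$ and $w_l$ on $U'$, in which the components of $E$ and $F$ are coordinate divisors.

For a contact vector $u$, let $U_u$ be obtained from $U\times\operatorname{Spec}R$ by adjoining invertible functions $\zeta_i$ with $z_i=t^{u_i}\zeta_i$, one for each component $E_i=\{z_i=0\}$ meeting $U$. The $R$-points of $U_u$ are the arcs in $U$ with contact vector $u$. The $\zeta_i$ and the remaining coordinates are \'etale coordinates on $U_u$ over $R$. Thus $U_u$ is smooth over $R$, and its cotangent bundle is the pull-back of $\Omega_W(\log E)$.

For each component $\{w_l=0\}$ of $F$, write $\pi^*w_l=\epsilon_l\prod z_i^{\beta_{li}}$. Here $\epsilon_l$ is a unit and only vertical indices occur. Put $v_l=\sum_i\beta_{li}u_i$, and define $U'_v$ in the same way as $U_u$. The functions $\epsilon_l\prod\zeta_i^{\beta_{li}}$ lift $\pi$ to a morphism $U_u\to U'_v$. It is smooth because $\pi$ is log smooth. For $b'\in U'_v(R)$, let $\cY(U,u,b')$ be its fibre over $b'$.

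This fibre is smooth over $R$ of relative dimension $n$, and on it $dy_1\wedge\dots\wedge dy_n$ is $t^{\kappa\cdot u}$ times a generator. The map $y$ is injective on its $R$-points, since $\sigma$ is an open immersion on $W\setminus E$. So the connected components of its $t$-adic completion are charts of order $\kappa\cdot u$. On them $\fA_j$ has order $(\mu u)_j$. This proves (1).

For (3), changing $u$ to $u'$ changes neither $v$ nor the set of positive entries. Hence it does not change the special fibre of $U_u\to U'_v$. So $\cY(U,u',b')$ has a nonempty special fibre whenever $\cY(U,u,b')$ does, and it then has an $R$-point by Hensel's lemma.

For (2), choose a nonzero $P\in k[S][y]$ vanishing on $\sigma(E)$. Let $S_1$ be the union of $\tau(F)$, the locus over which $\tau$ is not an isomorphism, and the common zero set of the coefficients of $P$. Let $b\notin S_1(R)$. Then $b$ has a unique lift $b'\in S'(R)$, and $P(b,y)$ is a nonzero polynomial.

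Let $Z$ be a component of $\Cont_{\fA(b)}(m)$ of codimension $c_b(m)$. By (C1), $\ord_tP(b,y)$ is bounded on a nonempty open subset $Z^\circ\subset Z$. For $y\in Z^\circ$, the arc $(b,y)$ lifts to a good arc over $b'$ with $u_i\le\ord_tP(b,y)$ for all $i$. Therefore finitely many of the charts above cover $Z^\circ$. Now apply (C2) and Lemma~\ref{chart}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}]
If some $\fA_j$ is zero, take $m_j=\lceil |a|/\min I\rceil$ and all other entries zero. Otherwise we use the notation above and induction on $\dim S$. Let $C_1\ge1$ be a constant that works for all components of $S_1$, and put $N_1=C_1(1+|a|)$.

We may assume that $b\notin S_1(R)$. Let $m$ be a witness, and put
\[
\alpha_i=\kappa_i-\sum_je_j\mu_{ji}.
\]
By Lemma~\ref{tor}(2), there is a good arc $\gamma$ over $b$ with $\mu u\ge m$ and $\kappa\cdot u\le c_b(m)$. In particular $\alpha\cdot u\le a$.

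\smallskip
\emph{Case 1: $u_i>N_1$ for some vertical $E_i$.}
Choose formal coordinates at the closed point of $\gamma$ in which the components of $E$ are coordinate divisors, with $E_i=\{z_i=0\}$. Define $\gamma_\lambda$ by multiplying the coordinate $z_i$ of $\gamma$ by $\lambda$ and keeping the other coordinates. This is a $k[\lambda][[t]]$-point of $W$, congruent to $\gamma$ modulo $t^{u_i}$. Write $\sigma(\gamma_\lambda)=(b_\lambda,y_\lambda)$.

For $\lambda\ne0$, the arc $\gamma_\lambda$ is good and has contact vector $u$. Lemmas~\ref{tor}(1), \ref{chart} and \ref{semi} give
\[
c_{b_0}(m)\le\kappa\cdot u\le c_b(m).
\]
So $m$ is a witness for $b_0$. The arc $\gamma_0$ lies in $E_i$, so $b_0\in S_1(R)$. By induction, $b_0$ has a witness $m'$ with $|m'|\le N_1$. Since $b_0\equiv b$ modulo $t^{u_i}$ and $u_i>N_1$, the vector $m'$ is also a witness for $b$.

\smallskip
\emph{Case 2: $u_i\le N_1$ for every vertical $E_i$.}
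As $e$ varies in $I^s$, the numbers $\alpha_i$ lie in a bounded ACC set. So there is an $\eta>0$, independent of $e$, such that $\alpha_i<0$ implies $\alpha_i\le-\eta$.

Let $u'$ be obtained from $u$ by replacing every positive horizontal entry by $1$. If $\alpha_i\ge0$ for all these entries, then $\alpha\cdot u'\le a$. Otherwise choose one of them with $\alpha_i\le-\eta$, and replace it by the least positive integer for which $\alpha\cdot u'\le a$. In both cases $|u'|\le C_2(1+|a|)$, with $C_2$ independent of $b$, $e$ and $a$.

By Lemma~\ref{tor}(3) and (1), we have $c_b(\mu u')\le\kappa\cdot u'$. Hence $\mu u'$ is a witness of the required size.
\end{proof}

\section{Arbitrary ideals}\label{sec:slice}

\begin{lemma}\label{slice}
Let $\fa$ be a tuple of nonzero ideals generated by elements of $R[y]$, and suppose that $c=c_\fa(m)$ is finite. After permuting the coordinates, there are integers $0\le d_1\le\dots\le d_n$ with sum $c$ for which the following holds.

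Let $0\le r<n$, let $c'=d_1+\dots+d_r$, and let $l\gg0$. There is a constructible set $Z'\subset R_l^r$ of codimension $c'$ such that, for each $z\in Z'$, the fibre of $\Cont_\fa(m)\subset R_l^n$ over $z$ meets some residue class modulo $t^{d_{r+1}}$ in a set of codimension at most $c-c'$ in $R_l^{n-r}$.
\end{lemma}

\begin{proof}
Let $b$ be the vector of coefficients of a set of generators of the $\fa_j$. Let $S$ be the smallest closed subvariety of the corresponding affine space over $k$ with $b\in S(R)$. Then $b\notin S_1(R)$. By Lemma~\ref{tor}(1),(2), there is a chart $(\cY,h)$ of order at most $c$ with image in $\Cont_\fa(m)$. By Lemma~\ref{chart}, its order equals $c$.

We perform Gaussian elimination over the discrete valuation ring at the generic point of the special fibre. At step $i$, choose among the remaining forms $dh_j$ one of least $t$-order modulo the basis vectors already chosen. Rename it $dh_i$, and call this order $d_i$. After shrinking $\cY$, we obtain a basis $\omega_1,\dots,\omega_n$ of $\Omega_{\cY/R}$ and regular functions $g_{ij}$ such that
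\begin{equation}\label{triangular}
dh_i=t^{d_i}\omega_i+\sum_{j<i}g_{ij}\,t^{d_j}\omega_j,
\qquad d_1\le\dots\le d_n .
\end{equation}
Taking determinants gives $\sum d_i=c$.

The forms $\omega_i$ identify each tangent space of $\cY(R_l)$ with $R_l^n$. Consider
\[
\psi=(h_1,\dots,h_r)\colon\cY(R_l)\to R_l^r .
\]
By \eqref{triangular}, $d\psi$ has rank $rl-c'$ everywhere. Since the characteristic is zero, the image $Z'$ of $\psi$ has codimension $c'$.

A tangent vector killed by $d\psi$ is killed by $t^{d_j}\omega_j$ for all $j\le r$. By \eqref{triangular}, every $dh_i$ then vanishes on it modulo $t^{d_{r+1}}$. Hence $h$ is constant modulo $t^{d_{r+1}}$ on each irreducible component $\Phi$ of a fibre of $\psi$.

We have $\dim\Phi\ge(n-r)l+c'$. The fibres of $h$ at level $l$ have dimension $c$, by Lemma~\ref{chart}. Thus $\dim h(\Phi)\ge(n-r)l-(c-c')$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
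Suppose the theorem fails. Then there is a sequence of triples $(\fa,e,a)$, with witnesses $m$ of least possible size $|m|$, such that $|m|\to\infty$. We suppress the index of the sequence.

Adding $t^{|m|}$ to each ideal does not change $c_\fa(m')$ for $|m'|\le|m|$. So we may assume that Lemma~\ref{slice} applies. Put $c=c_\fa(m)$.

Lowering a positive entry of $m$ by one does not give a witness, so
\[
c>a+e\cdot m-\sup I .
\]
Since $d_n\ge c/n$, the ratio $d_n/|m|$ is eventually bounded below by a positive number. After passing to a subsequence, there are therefore fixed integers $0\le r<n$ and $D\ge1$ with
\[
c':=d_1+\dots+d_r=o(|m|),\qquad D\,d_{r+1}\ge|m| .
\]

Take $l\ge|m|$ large, and take $Z'$ as in Lemma~\ref{slice}. Let $z\in Z'$, and lift it to $R^r$. Let $y_0\in R^{n-r}$ lie in the residue class given by the lemma. In $n-r$ variables $y$, define
\[
\fb_j=\fa_j(z,\,y_0+y)+(y)^D\subset R[y].
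\]
On $t^{d_{r+1}}R^{n-r}$ the ideal $(y)^D$ has order at least $|m|$. Hence $c_\fb(m)\le c-c'$, and $m$ is a witness for $(\fb,e,a-c')$.

Let $Q$ be the rank of the free $R$-module $R[y]/(y)^D$. Each $\fb_j$ is generated by $(y)^D$ and $Q$ polynomials of degree less than $D$. So all the tuples $\fb$, for all $z$ and all terms of the sequence, belong to one family over $\A^{sQ^2}$. By Proposition~\ref{family}, there is a witness $m'$ for $(\fb,e,a-c')$ with
\[
|m'|\le C(1+a_0+c')<|m|,
\]
where the last inequality holds far enough along the sequence. Since $\fb_j\supset\fa_j(z,y_0+y)$, we obtain
\begin{equation}\label{fibre}
c_{\fa(z,\cdot)}(m')\le a-c'+e\cdot m' .
\end{equation}

There are finitely many $m'$ with $|m'|<|m|$. For each of them, the set of $z\in Z'$ satisfying \eqref{fibre} is constructible. These sets cover $Z'$, so one of them has codimension $c'$. For that $m'$, adding the codimensions of base and fibre gives $c_\fa(m')\le a+e\cdot m'$. This contradicts the minimality of $|m|$.
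\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Discard the ideals not contained in $\fm_x$. If $\sum e_j>n$, then the blow-up of $x$ computes $\mld_x(X,\fa)=-\infty$. So we may assume that $\sum e_j\le n$. This bounds the exponents and the number of factors.

In formal coordinates, the arcs through $x$ are the points $ty$ with $y\in R^n$. Let $c(m)$ be the codimension function of the ideals $\fa_j(ty)$. The description of contact loci in \cite{ELM} gives
\begin{equation}\label{elm}
n+c(m)=\min\{q\,a_E(X):\ q\ord_E\fa_j\ge m_j\text{ for all }j\},
\end{equation}
where $q$ runs over positive integers and $E$ over divisors with centre $x$.

Put $a=\mld_x(X,\fa)-n\in[-n,0]$ if the minimal log discrepancy is finite, and $a=-n-1$ otherwise. By \eqref{elm}, a witness exists. By Theorem~\ref{core}, there is one with $|m|\le N_0$, where $N_0$ depends only on $n$ and $I$. A pair $(q,E)$ attaining the minimum in \eqref{elm} satisfies
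\[
q\,a_E(X,\fa)\le n+a,\qquad a_E(X)\le n+e\cdot m\le n+nN_0 .
\]
This proves (1).

It also shows that $\mld_x(X,\fa)$ equals $\min_{|m|\le N_0}(n+c(m)-e\cdot m)$ when this number is nonnegative, and equals $-\infty$ otherwise. This proves (2). It proves the ACC as well, because at the minimum the entries of $m$ and the number $c(m)$ are bounded nonnegative integers.
\end{proof}

\section{Lci quotients}\label{sec:twisted}

Let $(X,B)$ be an lc pair of dimension $n\ge1$ which is an lci quotient at $x$, and put $D=\sum e_jD_j$. After an \'etale base change, we may assume that $G$ fixes a point $o\in V$ over $x$ and that every $D_j$ contains $o$. For a divisor $E$ over $V$, let $r_E$ be the order of its inertia group in $G$; this group is cyclic. The ramification formula \cite[proof of Proposition 5.20]{KM} gives
\begin{equation}\label{ram}
\mld_x(X,B)=\min_E\ a_E(V,D)/r_E,
\end{equation}
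where $E$ runs over divisors with centre $o$.

Fix an isomorphism $\mathbf e$ from $\Q/\Z$ to the roots of unity of $k$. Let $g\in G$. After shrinking $V$, embed it $g$-equivariantly in a smooth affine variety $M$ with $T_oM=T_oV$. Put $N=\dim M$ and $p=N-n$. Choose the following eigenfunctions of $g$ on $M$:
\begin{itemize}
\item local coordinates $x_1,\dots,x_N$ at $o$;
\item generators $f_1,\dots,f_p\in\fm_o^2$ of the ideal of $V$;
\item functions $f_{p+1},\dots,f_s$ whose restrictions to $V$ define the divisors $D_j$, renumbered accordingly.
\end{itemize}
Put $e_1=\dots=e_p=1$. We call these data a \emph{presentation adapted to $g$}. It is also adapted to every power of $g$.

A \emph{weight} of $g$ is a vector $\theta\in\Q_{>0}^N$ with $g^*x_i=\mathbf e(\theta_i)x_i$. Write $t^\theta y=(t^{\theta_i}y_i)_i$. For $\nu\in\R^s$ put
\begin{gather*}
Z(\theta,\nu)=\{y\in R^N:\ \ord_tf_j(t^\theta y)\ge\nu_j\text{ for all }j\},\\
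\Lambda(\theta,\nu)=|\theta|+\codim Z(\theta,\nu)-e\cdot\nu .
\end{gather*}
Let $r$ be the order of $g$. The set $Z(\theta,\nu)$ is invariant under the action
\begin{equation}\label{rotate}
y_i(t)\longmapsto\omega^{r\theta_i}y_i(\omega^rt),\qquad\omega\in k^* .
\end{equation}
This action contracts $R^N$ to $0$. So every component of $Z(\theta,\nu)$ contains $0$.

The next statement is a form of the inversion of adjunction of Nakamura and Shibata \cite{NS}. We include a proof, which also covers ramification in codimension one.

\begin{proposition}\label{formula}
\begin{enumerate}
\item We have $\Lambda(\theta,\nu)\ge\mld_x(X,B)$ for every $g$, every adapted presentation, every weight $\theta$ and every $\nu$.
\item Equality holds for some $g$, some adapted presentation, the weight $\theta\in(0,1]^N$, and some $\nu\in\Q_{\ge0}^s$ with $g^*f_j=\mathbf e(\nu_j)f_j$.
\end{enumerate}
\end{proposition}

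\begin{proof}
For $d\in\N^N$, the map $y\mapsto t^dy$ raises codimensions by $|d|$. So replacing $\theta$ by the weight in $(0,1]^N$ does not increase $\Lambda$. Rounding each $\nu_j$ up to the least nonnegative rational number with $g^*f_j=\mathbf e(\nu_j)f_j$ does not change $Z(\theta,\nu)$. We assume both normalizations.

A \emph{twisted arc} is a $k[[t^{1/r}]]$-point which is equivariant when $g$ acts by $t^\beta\mapsto\mathbf e(\beta)t^\beta$. The twisted arcs of $M$ through $o$ are exactly the arcs $t^\theta y$ with $y\in R^N$.

\smallskip
\emph{Step 1: charts of twisted arcs.}
The divisor of $f_1\cdots f_s$ has simple normal crossings at the generic point of $V$. Take a $g$-equivariant projective log resolution $\rho\colon M'\to M$ of $\fm_o\cdot f_1\cdots f_s$ which is an isomorphism there \cite{BDMV}. Let $\Gamma$ be the union of the exceptional locus and the zero locus of the pulled-back ideal.

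Let $V'$ be the strict transform of $V$. Let $H_1,\dots,H_p$ be the components of $\Gamma$ containing $V'$, where $f_j$ vanishes on $H_j$, and let $\Gamma'$ be the union of the other components. Then $V'=H_1\cap\dots\cap H_p$ and $\rho^{-1}\rho(\Gamma')=\Gamma'$. After blowing up strata of $\Gamma'$, we may assume that distinct components in one $g$-orbit are disjoint.

We can then cover the fixed locus of $g$ by finitely many invariant affine open sets $U$ with the following properties. Each $U$ has \'etale coordinates $z_1,\dots,z_N$ which are eigenfunctions of $g$. The components of $\Gamma\cap U$ are coordinate divisors. The fixed locus in $U$ is cut out by the non-invariant coordinates.

Let $\alpha_i$ be the log discrepancy of $\{z_i=0\}$ with respect to $(M,\sum e_j\operatorname{div}f_j)$. It is zero for the divisors $H_j$. By adjunction, on $V'\cap U$ we have
\begin{equation}\label{adj}
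K_{V'}+{\sum}'(1-\alpha_i)\{z_i=0\}|_{V'}=\rho^*(K_V+D),
\end{equation}
where $\sum'$ omits the coordinates defining the $H_j$.

Call $u\in\Q_{\ge0}^N$ \emph{admissible} for $U$ if $g^*z_i=\mathbf e(u_i)z_i$ for all $i$, and $u_i>0$ for some divisor $\{z_i=0\}$ mapping to $o$. Let $C(U,u)\subset R^N$ be the image of the set of twisted arcs in $U$ with
\[
\ord z_i=u_i\ \text{ if }\{z_i=0\}\subset\Gamma,
\qquad \ord z_i\ge u_i\ \text{ otherwise.}
\]

The locus $\Sigma=\{z_i=0\text{ whenever }u_i>0\}$ is fixed pointwise by $g$. The completion of $U$ along $\Sigma$ is equivariantly isomorphic to $\Sigma\times\operatorname{Spf}k[[z_i:u_i>0]]$. The substitution $z_i=t^{u_i}\zeta_i$ therefore identifies the arcs just described with $T(R)$, where $T$ is an affine open subset of the product of $\Sigma$ with an affine space.

Since $\rho(\Sigma)\subset\{o\}$, the functions $y_i=t^{-\theta_i}x_i$ lie in $k[T][[t]]$. They define an injective map on $T(R)$, because $\rho$ is an open immersion outside $\Gamma$. Its Jacobian has order $\sum(k_i+1)u_i-|\theta|$, where $k_i$ is the coefficient of $\{z_i=0\}$ in $K_{M'/M}$. Thus the components of $T$ are charts. The orders of the $f_j$ are constant on $C(U,u)$. If this set is nonempty, Lemma~\ref{chart} gives
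\begin{equation}\label{level}
|\theta|+\codim C(U,u)-\sum_je_j\ord f_j=\sum_i\alpha_iu_i .
\end{equation}

Let $\fb$ be the ideal of $\rho(\Gamma')$. Any set of twisted arcs through $o$ on which $\ord\fb$ and all $\ord f_j$ are bounded is covered by finitely many sets $C(U,u)$. Indeed, the lifts of these arcs have bounded contact with $\Gamma$, and for the other coordinates we may take $u_i\in[0,1)$.

\smallskip
\emph{Step 2: the upper bound in} (2).
Let $E$ attain the minimum in \eqref{ram}. Let $g$ be the generator of its inertia group which acts by $\mathbf e(1/r_E)$ on the class of a uniformizer. The centre of $E$ on $V'$ is fixed pointwise by $g$; choose $U$ meeting it.

For the coordinates defining the $H_j$, choose any $u_i>0$ with $g^*z_i=\mathbf e(u_i)z_i$. For the others, put $u_i=\ord_E(z_i|_{V'})/r_E$. Then $u$ is admissible and $C(U,u)$ is nonempty. A reduced simple normal crossing divisor is lc, so \eqref{adj} gives $a_E(V,D)/r_E\ge\sum\alpha_iu_i$. Let $\nu_j$ be the order of $f_j$ on $C(U,u)$. By \eqref{level}, we get $\Lambda(\theta,\nu)\le\mld_x(X,B)$.

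It remains to prove (1).

\smallskip
\emph{Step 3: every $g$ has a fixed point in $V'$ over $o$.}
Apply \cite[Lemma 1]{Xu} to the klt pair formed by $V/\langle g\rangle$ and its branch divisor. This gives a plt blow-up of the image of $o$. Its normalization in $k(V)$ is a plt blow-up of $o$, whose exceptional divisor is connected and normal, hence irreducible and $g$-invariant. This divisor is log Fano, so it is rationally connected \cite{Zha}.

Take an equivariant model dominating $V'$ on which this divisor is smooth. By the holomorphic Lefschetz formula, $g$ has a fixed point on the divisor. Its image in $V'$ is the required point.

\smallskip
\emph{Step 4: proof of} (1).
We may assume that $Z(\theta,\nu)$ is nonempty. Let $Z$ be a component of least codimension. It contains $0$, so it contains $t^lR^N$ for some $l$.

Choose eigencoordinates compatible with $\Gamma$ at the fixed point of Step 3. Set those defining the $H_j$ equal to zero, and set the others equal to large powers of $t$ with the correct characters. This is a twisted arc in $V'$ which is not contained in $\Gamma'$. Its image $\gamma_0$ lies in $Z$, satisfies $f_1=\dots=f_p=0$, and has $\beta:=\ord_{\gamma_0}\fb<\infty$.

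Let $L$ be a large integer, and let $Z_1$ be a component containing $\gamma_0$ of
\[
Z\cap\{\ord f_j\ge\nu_j+L\text{ for }j\le p\}.
\]
We have imposed $pL$ equations, so $\codim Z_1\le\codim Z+pL$.

The open subset of $Z_1$ on which $\ord\fb\le\beta$ is nonempty. Lifts of its arcs have contact at most $\beta$ with each component of $\Gamma'$. Since $L$ is large, these lifts meet every $H_j$. By (C1), (C2) and Step 1, some $C(U,u)$ meets this open subset and has codimension at most $\codim Z_1$. Then \eqref{level} gives
\[
\sum\alpha_iu_i\le|\theta|+\codim Z+pL-e\cdot\nu-pL=\Lambda(\theta,\nu).
\]
Moreover $u_i>0$ for the coordinates defining the $H_j$, so $\Sigma\subset V'$.

Let $v$ be the monomial valuation on $V'$, along a component of $\Sigma$, which gives the remaining coordinates the weights $u_i$. It has centre $o$ and is a positive multiple of some $\ord_E$. By \eqref{adj}, its log discrepancy with respect to $(V,D)$ is $\sum\alpha_iu_i$.

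The element $g$ acts on initial forms of $v$-degree $d$ by $\mathbf e(d)$. Hence $v$ takes integer values on $k(V)^G$. The value group of $\ord_E$ on $k(V)^G$ is $r_E\Z$, so $v=(q/r_E)\ord_E$ for a positive integer $q$. By \eqref{ram} and log canonicity,
\[
\sum\alpha_iu_i=q\,a_E(V,D)/r_E\ge\mld_x(X,B).\qedhere
\]
\end{proof}

\section{The ascending chain condition}\label{sec:acc}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $a_1<a_2<\cdots$ are minimal log discrepancies as in the theorem.

\smallskip
\emph{Step 1: bounded data.}
Apply Proposition~\ref{formula}(1) with $g=1$ and $\theta=(1,\dots,1)$, taking $\nu_j=2$ for $j\le p$ and $\nu_j=1$ for $j>p$. This gives
\[
0\le\mld_x(X,B)\le n-\sum_{j=1}^se_j .
\]
So $N$, $s$, the exponents and the numbers $a_i$ are all bounded. We may assume that $N$ and $s$ are constant.

For the $i$-th pair, take $g_i$, a presentation and a weight $\theta_i\in(0,1]^N$ as in Proposition~\ref{formula}(2). From now on, $e_i\in(I\cup\{1\})^s$ denotes its vector of exponents, and we suppress $i$ from the functions $f_j=\sum_wf_{j,w}x^w$. Let $\delta_i\in[0,1)^s$ record the characters by which $g_i$ acts on the $f_j$. Put $h_i=(\theta_i,\delta_i)$, and define linear forms on $\R^{N+s}$ by
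\[
\phi_i(\theta,\delta)=|\theta|-e_i\cdot\delta,
\qquad \ell_{j,w}(\theta,\delta)=w\cdot\theta-\delta_j .
\]
The series
\[
F_j=\sum_wf_{j,w}\,t^{\ell_{j,w}(h_i)}y^w
\]
lie in $k[y][[t]]$. For $m\in\N^s$ we have
\[
\Lambda(\theta_i,\delta_i+m)=\phi_i(h_i)+c_F(m)-e_i\cdot m .
\]

By Proposition~\ref{formula}, the minimum of this expression over $m$ is $a_i$. By Theorem~\ref{core}, it is attained with $|m|$ bounded independently of $i$. After passing to a subsequence, we may assume that $m$ and $c=c_F(m)$ are constant, that $h_i\to h_\infty=(\theta_\infty,\delta_\infty)$, and that each entry of $e_i$ is non-decreasing in $i$. Since $\delta_\infty+m\ge0$,
\[
\phi_i(h_i)+c-e_i\cdot m=a_i<\lim_{i'\to\infty}a_{i'}\le\phi_i(h_\infty)+c-e_i\cdot m .
\]
Therefore
\begin{equation}\label{negative}
\phi_i(h_i-h_\infty)<0 .
\end{equation}

\smallskip
\emph{Step 2: a power of $g_i$.}
Let $J$ be the set of coordinates at which $\theta_\infty$ is positive. For $w\in\N^N$, let $w_J$ be obtained by setting the entries outside $J$ to zero. Fix an integer $L>|m|$. Let $\mathcal L$ be the finite set of forms $\ell_{j,w}$ with $w=w_J$ and $w\cdot\theta_\infty\le2L+4$. Choose $0<\eta<1$ such that, for each $\ell\in\mathcal L$, the number $\ell(h_\infty)$ is an integer or has distance at least $\eta$ from $\Z$.

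Consider the vectors
\[
\xi=(q-1)h_\infty-P,\qquad q\in\Z,\quad(q-1)\eta\ge L+1,\quad P\in\Z^{N+s}.
\]
A nonempty closed subsemigroup of a compact torus is a subgroup. So the closure of this set is a closed subgroup of $\R^{N+s}$, and near $0$ it is a linear subspace. Every neighbourhood of $0$ therefore contains finitely many of these vectors whose convex hull contains $0$. One of them satisfies $\phi_i(\xi)\le0$ for infinitely many $i$.

We fix such a $\xi$, with its $q$ and $P$, and pass to a subsequence. We take the neighbourhood so small that
\begin{itemize}
\item the entries of $\xi$ have absolute value less than $1/2$, and less than a quarter of every positive entry of $\theta_\infty$;
\item $|\ell(\xi)|<1$ for all $\ell\in\mathcal L$.
\end{itemize}
The $\theta$-entries of $\xi$ outside $J$ are integers, so they vanish.

For large $i$, put
\[
h'=(\theta',\delta')=qh_i-P=h_\infty+\xi+q(h_i-h_\infty).
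\]
The vectors $\theta'$ and $\theta_i$ are positive and are at least $\theta_\infty/2$ in each entry. The entries of $\delta'$ are at most $2$. In particular, $\theta'$ is a weight of $g_i^q$. By \eqref{negative},
\begin{equation}\label{gain}
\phi_i(h')-\phi_i(h_i)=\phi_i(\xi)+(q-1)\phi_i(h_i-h_\infty)<0 .
\end{equation}

\smallskip
\emph{Step 3: comparison of the contact loci.}
For a monomial $x^w$ occurring in $f_j$, put $d_w=\ell_{j,w}(h_i)\in\N$ and $d'_w=\ell_{j,w}(h')\in\Z$. If $\ell_{j,w_J}\notin\mathcal L$, then the bounds above give $d_w\ge L$ and $d'_w\ge L$.

Suppose instead that $\ell=\ell_{j,w_J}\in\mathcal L$, and put
\[
\varepsilon=\ell_{j,w}(h_i-h_\infty)=d_w-\ell(h_\infty).
\]
By the choice of $\eta$, either $\varepsilon=0$ or $|\varepsilon|\ge\eta$. The entries of $\theta_i-\theta_\infty$ outside $J$ are positive, and $\mathcal L$ is finite. Hence $\varepsilon\ge\ell(h_i-h_\infty)>-\eta$ for large $i$, uniformly in $w$. So $\varepsilon=0$ or $\varepsilon\ge\eta$. The integer
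\[
d'_w-d_w=\ell(\xi)+(q-1)\varepsilon
\]
is zero in the first case and is at least $L$ in the second.

It follows that $F'_j=\sum_wf_{j,w}t^{d'_w}y^w$ lies in $k[y][[t]]$. It also follows that
\[
F_{j,\lambda}=\sum_{d_w<L}\lambda^{d'_w-d_w}f_{j,w}\,t^{d_w}y^w
\]
is a polynomial in $\lambda$, and that $F_{j,0}\equiv F'_j$ modulo $t^L$.

Write $P=(P',P'')\in\Z^N\times\Z^s$. Since $d'_w-d_w=(q-1)d_w-w\cdot P'+P''_j$, for $\lambda\ne0$ we have
\[
F_{j,\lambda}(t,y)\equiv\lambda^{P''_j}F_j(\lambda^{q-1}t,\lambda^{-P'}y)\pmod{t^L}.
\]
Thus $c_{F_\lambda}(m)=c$ for $\lambda\neq0$. Each set $\Cont_{F_\lambda}(m)$ is invariant under the action \eqref{rotate} for the weight $\theta_i$, so all its components contain $0$. Lemma~\ref{semi}, with $y_\lambda=0$, gives $c_{F'}(m)\le c$.

Together with \eqref{gain}, this gives
\[
\Lambda(\theta',\delta'+m)=\phi_i(h')+c_{F'}(m)-e_i\cdot m<a_i .
\]
This contradicts Proposition~\ref{formula}(1) for $g_i^q$.
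\end{proof}

We pass between closed and non-closed points using \cite[Proposition 2.1]{Am1}. If $(Y,B_Y)$ is lc and $z\in Y$ has positive codimension, then a general closed point $y\in\overline{\{z\}}$ satisfies
\begin{equation}\label{generic}
\mld_y(Y,B_Y)=\mld_z(Y,B_Y)+\dim\overline{\{z\}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $(X,B=\sum b_jB_j)$ be an lc threefold pair with $b_j\in I\setminus\{0\}$, and let $E$ compute $\mld_x(X,B)$. If $(Y,B_Y)\to(X,B)$ is a crepant proper birational morphism and $z$ is the generic point of the centre of $E$ on $Y$, then
\[
\mld_z(Y,B_Y)=\mld_x(X,B).
\]
So we may add $1$ to $I$ and pass to a $\Q$-factorial dlt modification \cite[Theorem 3.1]{KK}. Then $X$ is $\Q$-factorial and klt.

Shrink $X$ around $x$ so that multiples of $K_X$ and of all the $B_j$ are principal. Adjoin the corresponding roots of their equations and normalize. We obtain a Galois cover $\widetilde X\to X$, \'etale in codimension one, on which the pull-backs of $K_X$ and of the $B_j$ are Cartier. Let $G$ be its group. The variety $\widetilde X$ is klt and its canonical divisor is Cartier, so it is canonical.

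Run a $G$-equivariant minimal model program over $\widetilde X$ on an equivariant resolution. This gives a crepant projective $G$-morphism $V\to\widetilde X$ with $V$ terminal. Since $K_V$ is Cartier, Reid's theorem \cite[Corollary 5.38]{KM} shows that $V$ has only isolated cDV singularities. These are hypersurface singularities.

The pull-back of $K_X+B$ to $V$ is $K_V+\sum b_jD_j$, where the total transforms $D_j$ of the $B_j$ are $G$-invariant effective Cartier divisors. Put $Y=V/G$, and let $B_Y$ be the crepant boundary. Then $(Y,B_Y)$ is an lci quotient with coefficients in $I\setminus\{0\}$ at every closed point.

By \eqref{generic}, one of the numbers $\mld_x(X,B)+d$ with $d\in\{0,1,2\}$ lies in the ACC set of Theorem~\ref{C}. A finite union of ACC sets satisfies the ACC.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Shokurov's argument \cite{Sh2} shows that a given sequence of flips is finite under two conditions. The first is that the minimal log discrepancy is lower semicontinuous on the closed points of each $(X_i,B_i)$. The second is that the minimal log discrepancies of these pairs, at all points, satisfy the ACC. For quotient singularities the first is a theorem of Nakamura \cite{Nak}. The second follows from Theorem~\ref{C} and \eqref{generic}.
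\end{proof}

\end{document}
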